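\documentclass[10pt]{article}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newcommand{\bR}{\mathbb R}\newcommand{\bC}{\mathbb C}\newcommand{\bZ}{\mathbb Z}\newcommand{\bB}{\mathbb B}
\newcommand{\fA}{\mathbf A}\newcommand{\fB}{\mathbf B}\newcommand{\fD}{\mathbf D}\newcommand{\fE}{\mathbf E}
\newcommand{\fJ}{\mathbf J}\newcommand{\fL}{\mathbf L}\newcommand{\fM}{\mathbf M}\newcommand{\fN}{\mathbf N}
\newcommand{\fP}{\mathbf P}\newcommand{\fR}{\mathbf R}\newcommand{\fS}{\mathbf S}\newcommand{\fT}{\mathbf T}
\newcommand{\fU}{\mathbf U}\newcommand{\fW}{\mathbf W}\newcommand{\fZ}{\mathbf Z}
\newcommand{\fa}{\mathbf a}\newcommand{\fb}{\mathbf b}\newcommand{\fc}{\mathbf c}\newcommand{\fq}{\mathbf q}
\newcommand{\sA}{\mathscr A}\newcommand{\sF}{\mathscr F}\newcommand{\sG}{\mathscr G}\newcommand{\sN}{\mathscr N}
\newcommand{\sR}{\mathscr R}\newcommand{\sS}{\mathscr S}\newcommand{\sV}{\mathscr V}
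\newcommand{\sX}{\mathscr X}\newcommand{\sY}{\mathscr Y}\newcommand{\cL}{\mathcal L}
\newcommand{\rd}{\mathrm d}\newcommand{\re}{\mathrm e}\newcommand{\ri}{\mathrm i}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\wick}[1]{{:}#1{:}}
\newcommand{\VERT}[1]{|\!|\!|#1|\!|\!|}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Construction of an interacting conformal fixed point\\ in four dimensions using the Polchinski flow equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We exhibit a four-dimensional model with the ordinary Laplacian as its kinetic term and a pointwise quartic interaction whose critical scaling limit is not Gaussian. The field is an $n\times n$ matrix of anticommuting scalars, with $n$ large but finite. For an open set of bare couplings the rescaled Schwinger functions converge to M\"obius covariant distributions. The field has the anomalous scaling dimension $1-6n^{-4}+O(n^{-6})$, and the truncated four-point function does not vanish. The model is not reflection positive.

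The limit is governed by a fixed point of Caswell--Banks--Zaks type, at which the one-loop and two-loop terms of the beta function balance. We construct it non-perturbatively by solving the Polchinski equation in the norm introduced by Duch for the Gross--Neveu model.
\end{abstract}

\tableofcontents

\section{Introduction}

In the renormalization group (RG) description of critical phenomena, the behavior of a model at large distances is encoded in a flow of potentials. One starts from a Gaussian field perturbed by a potential $V$. Integrating out the fluctuations at distances below $\re^t$ and rescaling space and the field produces an effective potential $V_t$, which solves the Polchinski equation~\cite{Pol84}. If $V_t$ tends to zero, the scaling limit is a free field. If it tends to a fixed point that is not quadratic, one expects an interacting conformal field theory with anomalous scaling dimensions.

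Whether the second alternative can occur for a local model in four dimensions is an old question. For the Ising and $\varphi^4$ models it cannot~\cite{AD21}. On the other hand, Caswell~\cite{Cas74} and Banks and Zaks~\cite{BZ82} argued that in some gauge theories the field content can be chosen so that the one-loop term of the beta function nearly vanishes. The two-loop term then creates a zero at weak coupling. To our knowledge, no fixed point of this kind has been constructed, and no four-dimensional model with a local kinetic term and a local interaction has been proved to have an interacting scaling limit. The known constructions near marginality obtain their small parameter by giving up locality: the kinetic operator is replaced by a fractional power or by a hierarchical substitute.

In this work we give such a model. It consists of symplectic fermions, that is, of anticommuting scalar fields, and its only adjustable structure is the number of components. We construct the fixed point, prove that it attracts an open set of local bare interactions once the mass is tuned, and show that the scaling limit is non-Gaussian and conformally covariant.

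\subsection{Main results}

Let $\psi(x)$ and $\bar\psi(x)$, $x\in\bR^4$, be $n\times n$ matrices with Grassmann entries. Fix a smooth radial function $\vartheta$ on $\bR^4$, non-increasing in $|k|$, such that $\vartheta(k)=1$ for $|k|\le1$ and $\vartheta(k)=0$ for $|k|\ge2$. On the torus of side $\ell\geq1$ let $\langle\cdot\rangle_\ell$ be the Gaussian Berezin integral whose only non-zero covariances are
\[
 \langle\psi_{ab}(x)\bar\psi_{ba}(y)\rangle_\ell=G^\ell(x-y),\qquad
 G^\ell(x):=\ell^{-4}\sum_{k\in(2\pi/\ell)\bZ^4\setminus\{0\}}\frac{\vartheta(k)}{|k|^2}\,\re^{\ri k\cdot x}.
\]
It corresponds to the action $\int\tr\partial_\mu\bar\psi\,\partial_\mu\psi$ with a unit ultraviolet cutoff and with the zero mode removed. Set $Q_j:=\tr\big((\bar\psi\psi)^j\big)$ and
\begin{equation}\label{eq:model}
 V:=\int_{[0,\ell]^4}\big(\lambda_1Q_1^2+\lambda_2Q_2+\nu Q_1\big)(x)\,\rd x,\qquad
 \mu_\ell(F):=\frac{\langle F\re^{V}\rangle_\ell}{\langle\re^{V}\rangle_\ell}.
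\end{equation}
We list the $N:=2n^2$ entries of $\psi$ and $\bar\psi$ as $\phi_1,\dots,\phi_N$. Then $\langle\phi_i(x)\phi_j(y)\rangle_\ell=\Omega_{ij}G^\ell(x-y)$, where $\Omega$ is an antisymmetric signed permutation matrix. Finally, let
\[
 \bar\lambda_1:=48\pi^2n^{-4},\qquad\bar\lambda_2:=16\sqrt3\,\pi^2n^{-3}.
\]

\begin{thm}\label{thm:main}
There exist $\delta>0$ and $n_\star$ such that for every $n\ge n_\star$ there are a real number
\[
 \Delta=1-6n^{-4}+O(n^{-6})
\]
and distributions $S^m\in\sS'(\bR^{4m})^{N^m}$, $m\ge1$, with the following properties.
\begin{itemize}
\item[(A)] Let $\lambda_1,\lambda_2\in\bR$ satisfy $|\lambda_j/\bar\lambda_j-1|\le\delta$. There exist $\nu\in\bR$ and $Z>0$ such that $\mu_\ell$ is well defined for all $\ell\ge1$ and, in the sense of tempered distributions,
\[
 \lim_{L\to\infty}\lim_{\ell\to\infty}(ZL^\Delta)^m\,
 \mu_\ell\big(\phi_{i_1}(Lx_1)\cdots\phi_{i_m}(Lx_m)\big)=S^m_{i_1\dots i_m}(x_1,\dots,x_m).
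\]
\item[(B)] $S^2_{ij}(x,y)=c\,\Omega_{ij}\,|x-y|^{-2\Delta}$ with $c>0$.
\item[(C)] The truncated four-point function associated with $(S^m)_{m\ge1}$ is not zero.
\item[(D)] For every M\"obius transformation $f$ of $\bR^4\cup\{\infty\}$ with conformal factor $|f'|$,
\[
 S^m(x_1,\dots,x_m)=\prod_{j=1}^m|f'(x_j)|^\Delta\;S^m(f(x_1),\dots,f(x_m))
\]
as distributions on the set where all $f(x_j)$ are finite.
\end{itemize}
\end{thm}

\begin{proof}
Combine Theorems~\ref{thm:volume}, \ref{thm:convergence} and~\ref{thm:conformal}.
\end{proof}

\begin{rem}
Only the mass $\nu$ is tuned, and the limit does not depend on $(\lambda_1,\lambda_2)$. Read with $1/L$ as a short-distance cutoff, Item~(A) constructs a massless interacting continuum theory from fixed bare quartic couplings.
\end{rem}

\begin{rem}
Anticommuting scalars violate the relation between spin and statistics, and $\Delta<1$ lies below the unitarity bound. Thus the theorem does not provide a Wightman theory and does not conflict with~\cite{AD21}. The existence of a reflection positive example remains open.
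\end{rem}

\subsection{Method of the proof}

The analytic basis of the paper is an idea of Duch~\cite{Duc24}. In the usual kernel norms the Gaussian convolution reduces the radius of analyticity in the field, and the Polchinski equation cannot be closed. Duch measures a functional after shifting its argument by the free field, realized as a family of bounded operators. The convolution then becomes a conditional expectation, which is a contraction, while the bilinear term commutes with the shift. He used this to follow the Gross--Neveu flow out of the Gaussian fixed point. We use it in a scale invariant form, in which it produces a semigroup that damps the part of degree $m$ at rate $m$ (Lemma~\ref{lem:key}~(A)).

Three further ingredients are needed. The first is the model. Its two kinds of index loops have the values $n$ and $-n$, so the leading one-loop term of the beta function of $\lambda_2$ cancels while the two-loop term survives. The second concerns the anomalous dimension, which adds a term of second order in the field derivatives to the flow equation. We show that in Duch's norm this term is only of first order (Lemma~\ref{lem:key}~(C)), so the equation stays semilinear. The third is a way to handle large $n$. Our non-perturbative bounds are far too crude to see the fixed point, but their expansion parameter is $O(1/n)$ there. We combine them with sharp index counting in finitely many orders.

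Since the flow is continuous, the generator of dilations is available, and it can be commuted with the generator of special conformal transformations. This reduces Item~(D) to the absence of an integrated vector operator of dimension $-1$. That criterion is due to Delamotte, Tissier and Wschebor~\cite{DTW16} and goes back to~\cite{Pol88}.

\subsection{Possible generalizations}

We do not study composite operators, the stress tensor, or the independence of $\Delta$ from $\vartheta$. The beta function suggests that there is also a complete trajectory joining the Gaussian fixed point to the one constructed here. A similar cancellation might produce fixed points for sextic interactions in three dimensions. None of this is proved below.

\subsection{Overview of the literature}

Gaussian infrared behavior of weakly coupled $\varphi^4_4$ models was established in~\cite{GK85a,FMRS87,BBS14}. Non-Gaussian fixed points were constructed for hierarchical models, see e.g.~\cite{KW86}, and for bosons with a modified propagator~\cite{BDH98,BMS03,Sla18}. For fermions with a fractional kinetic term this was done by Gaw\k{e}dzki and Kupiainen~\cite{GK85b} and by Giuliani, Mastropietro and Rychkov~\cite{GMR21}. The latter paper, its sequel with Scola~\cite{GMRS24} and its continuous version~\cite{Gre24} treat long-range symplectic fermions in dimensions $d\le3$ and are the closest to ours. There the field keeps its free dimension, two-point functions are constructed, and conformal invariance is listed as an open problem. For local kinetic terms, anomalous dimensions have been controlled in two-dimensional models such as the Thirring model~\cite{BFM07}, and a construction of the three-dimensional Gross--Neveu model with many flavors was presented in~\cite{CFMS91}.

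The operator realization of Grassmann fields is due to~\cite{OS73}, and its filtered version to~\cite{DFG25}. Other rigorous treatments of the fermionic Polchinski equation are~\cite{KMS24,OS26}. The paper~\cite{Duc24} mentions asymptotically free symplectic fermions and weakly interacting fixed points as possible applications, but does not consider the present problem.

Several formal tools come from the physics literature. The Wick ordered flow equation is from~\cite{Wie88}, and the index counting from~\cite{tH74}. The way the anomalous dimension and the conformal generators enter the flow equation follows~\cite{IIS16,Son17,Ros17}. Our beta function is the continuation to $(n_1,n_2)=(n,-n)$ of that of the bosonic $U(n_1)\times U(n_2)$ model~\cite{PW84,CP04}. We derive the coefficients that we need. We have not seen its zero at $d=4$ discussed elsewhere.

\section{Strategy of the proof}\label{sec:strategy}

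This section is informal. We write $V_t$ as the integral of the translates of a density $v_t$, and we rescale the field at a rate $1+\gamma_t$ chosen so that $v_t$ never contains a kinetic term. The marginal part of $v_t$ then consists of the two quartic couplings. With $I:=1/(8\pi^2)$ their flow begins with
\[
 \dot\lambda_1=2I\big((4-n^2)\lambda_1^2+3\lambda_2^2\big)+\dots,\qquad
 \dot\lambda_2=12I\lambda_1\lambda_2+6I^2(5-n^2)\lambda_2^3+\dots
\]
For bosonic matrices the second equation would contain a term of order $n\lambda_2^2$, which is absent here. In the variables $\xi_j=\lambda_j/\bar\lambda_j$ the system becomes, to leading order,
\[
 \dot\xi_1=12n^{-2}(\xi_2^2-\xi_1^2),\qquad\dot\xi_2=72n^{-4}\xi_2(\xi_1-\xi_2^2),
\]
and $(1,1)$ is an attracting fixed point.

Our norms sum absolute values over all matrix indices. They control the flow when $N|\lambda|$ is small, and near the fixed point $N|\lambda|=O(1/n)$. To resolve a rate as small as $n^{-4}$, we solve the flow equation as a power series up to order ten. These finitely many orders are estimated by index counting, for which the expansion parameters $n^2\lambda_1$ and $n\lambda_2$ are $O(n^{-2})$. What remains is $O(n^{-11})$ and is treated by the contraction principle.

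Sections~\ref{sec:functionals}--\ref{sec:local} contain the norms and the linear estimates. The flow equation is set up in Sec.~\ref{sec:flow}, expanded in Sec.~\ref{sec:beta} and solved in Sec.~\ref{sec:fixed}. In Sec.~\ref{sec:volume} we identify the solution with the infinite volume limit of~\eqref{eq:model}. Sections~\ref{sec:convergence} and~\ref{sec:conformal} deal with the scaling limit and its symmetries.

\section{Functionals and symmetries}\label{sec:functionals}

In this section we fix the notation. Constants denoted by $C$ or hidden in $O(\cdot)$ are independent of $n$, and $n$ is always assumed to be large. Fourier multipliers are identified with their convolution kernels.

\begin{dfn}
The kernels $G,H,g,h$ on $\bR^4$ are defined by
\[
 \hat G=\frac{\vartheta}{|k|^2},\qquad\hat H=\frac{1-\vartheta}{|k|^2},\qquad
 \hat g=-\frac{k\cdot\nabla\vartheta}{|k|^2},\qquad\hat h=\frac{2\vartheta(1-\vartheta)}{|k|^2}.
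\]
We fix $\varkappa\ge1$ such that $4G(0)\le\varkappa^2$ and $4G^\ell(0)\le\varkappa^2$ for all $\ell\ge1$.
\end{dfn}

The functions $\hat g$ and $\hat h$ are smooth and supported in $\{1\le|k|\le2\}$, and $g=(2+x\cdot\nabla)G$. The kernel $H$ is integrable and decays rapidly, and $G+H=(4\pi^2|x|^2)^{-1}$.

\begin{dfn}\label{dfn:kernel}
Let $\bB:=\{k\in\bR^4:|k|<3\}$. A kernel of degree $m$ with values in a Banach space is an antisymmetric Bochner integrable function $F^m$ on $(\{1,\dots,N\}\times\bR^4)^m$. Two kernels are identified if their Fourier transforms agree on $\bB^m$. We set
\[
 |F^m|_p:=\inf\sum_{i_1,\dots,i_m}\int\|F^m_{i_1\dots i_m}(x)\|\,\big(1+\operatorname{diam}\{0,x_1,\dots,x_m\}\big)^p\,\rd x,
\]
where the infimum runs over representatives. A functional is a series
\[
 F=\sum_{m\ge0}\sum_{i_1,\dots,i_m}\int F^m_{i_1\dots i_m}(x)\,\phi_{i_1}(x_1)\cdots\phi_{i_m}(x_m)\,\rd x,
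\]
and its kernel norm is $|F|_{\rho,p}:=\sum_m(\varkappa\rho)^m|F^m|_p$. Kernels are complex valued unless stated otherwise.
\end{dfn}

The kernel norm is submultiplicative. Fix a Schwartz function $\chi$ with $\hat\chi=1$ on $\bB$. The field $\partial^a\phi_i(x)$ is the functional with kernel $\partial^a\chi(x-\cdot)$. From now on $Q_j$ and $E:=\tr\partial_\mu\bar\psi\,\partial_\mu\psi$ are evaluated at the origin.

\begin{dfn}
For a symmetric kernel $\kappa(x,y)$ the operator $\fD_\kappa$ is the sum, over all pairs of fields, of the contraction $\phi_i(x)\phi_j(y)\mapsto\Omega_{ij}\kappa(x,y)$. The homomorphisms $\tau_y$ and $\fS_t$, $t\ge0$, are defined by $\tau_y\phi(x)=\phi(x+y)$ and $\fS_t\phi(x)=\re^{-t}\phi(\re^{-t}x)$. We set
\begin{gather*}
 \Gamma_\kappa(F,F'):=\fD_\kappa(FF')-(\fD_\kappa F)F'-F\fD_\kappa F',\qquad
 \fB_\kappa(v,F):=\int\Gamma_\kappa(\tau_yv,F)\,\rd y,\\
 \wick F:=\re^{-\fD_G}F,\qquad\fP_t:=\re^{-\fD_G}\,\fS_t\,\re^{\fD_G}.
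\end{gather*}
\end{dfn}

All kernels $\kappa$ that we use have Fourier support in $|k|\le2$ in each variable, so these maps respect the identification of kernels. The semigroup $\fP_t$ is the Gaussian convolution with covariance $(\vartheta(k)-\vartheta(\re^tk))/|k|^2$ followed by $\fS_t$. Its generator is
\[
 \fL_0:=\fD_g-\delta_D,
\]
where $\delta_D$ is the derivation with $\delta_D\phi=(1+x\cdot\nabla)\phi$.

\begin{dfn}\label{dfn:sym}
A functional is a \emph{singlet} if each of its kernels is invariant under the maps $(\psi,\bar\psi)\mapsto(U\psi U',U'^{-1}\bar\psi U^{-1})$, $U,U'\in U(n)$, and under the charge conjugation $(\psi,\bar\psi)\mapsto(\bar\psi^{\mathrm t},-\psi^{\mathrm t})$. It is \emph{null} if $\hat F^m$ vanishes on $\bB^m\cap\{k_1+\dots+k_m=0\}$ for all $m\ge1$. The null functionals form a space $\sN$.
\end{dfn}

\begin{rem}\label{rem:sym}
These symmetries preserve $\Omega$, and $Q_1,Q_2,E$ are singlets. A density $v$ is null if and only if $\int\tau_yv\,\rd y$ does not depend on the field. By momentum conservation, $\sN$ is preserved by $\fP_t$ and, for translation invariant $\kappa$, by $\fD_\kappa$ and $\fB_\kappa(v,\cdot)$. Moreover $\fB_\kappa(v,\cdot)=0$ if $v\in\sN$. The transposition $(\psi,\bar\psi)\mapsto(\psi^{\mathrm t},\bar\psi^{\mathrm t})$ preserves $\Omega$, $Q_1$ and $E$ and reverses the sign of $Q_2$.
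\end{rem}

\section{Scale decomposition of free field}\label{sec:field}

In this section we introduce a scale invariant version of the norm of~\cite{Duc24} and prove the three estimates on which the construction rests.

\begin{dfn}
Let $\mathfrak h:=L^2([1,\infty)\times\bR^4,\frac{\rd s}s\frac{\rd k}{(2\pi)^4})$ and
$u_x(s,k):=\re^{\ri k\cdot x}(-s\partial_s\vartheta(sk))^{1/2}/|k|$.
On the antisymmetric Fock space over $\mathfrak h\otimes\bC^N$ define
\[
 \Psi_i(x):=a^*(u_x\otimes e_i)+\sum_j\Omega_{ij}\,a(u_x\otimes e_j).
\]
We denote by $\sF$ the closed unital algebra generated by these operators.
\end{dfn}

Since $\langle u_x,u_y\rangle=G(x-y)$, the operators $\Psi_i(x)$ anticommute, have norm at most $\varkappa$, and have covariance $\Omega G$ in the vacuum. Translations of $\Psi$ are implemented by unitaries, and so are the signed permutations of its components that preserve $\Omega$.

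\begin{dfn}\label{dfn:norm}
For a polynomial functional $F$ let $\fA F$ be the functional $F(\Psi+\phi)$, whose kernels take values in $\sF$. For $\rho\in[2,10]$ and $p\in[0,1000]$ we set
\[
 [F]_m:=(\varkappa\rho)^m|(\fA F)^m|_p,\qquad\|F\|:=\sum_m[F]_m,\qquad\|F\|':=\sum_mm\,[F]_m.
\]
The spaces $\sA_{\rho,p}$ and $\sA^+_{\rho,p}$ are the completions of the polynomials in the norms $\|F\|$ and $\|F\|+\|F\|'$. The lemmas of this and the next section hold for all such $\rho,p$ unless stated otherwise. Elsewhere, omitted indices mean $(\rho,p)=(10,1000)$.
\end{dfn}

\begin{lem}\label{lem:compare}
We have $|F|_{\rho,p}\le\|F\|\le|F|_{\rho+1,p}$, $\;|\re^{\fD_G}F|_{\rho,p}\le\|F\|$ and $\|\wick F\|\le|F|_{\rho+1,p}$.
\end{lem}

\begin{proof}
A product of $j$ fields $\Psi$, normal ordered or not, has norm at most $\varkappa^j$. By Wick's theorem $\fA\wick F$ is obtained from $\fA F$ by normal ordering. The binomial formula gives both bounds by $|F|_{\rho+1,p}$. The vacuum expectation maps $\fA F$ to $\re^{\fD_G}F$. A polynomial in $\Psi$ with constant term $c$ has spectrum $\{c\}$, so taking the constant term extends to a contraction $\sF\to\bC$. It maps $\fA F$ to $F$.
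\end{proof}

The bound $\|F\|\le|F|_{\rho+1,p}$ holds for every $\rho>0$. Applied with $\rho-1$ in place of $\rho$, it shows that an element of $\sA_{\rho,p}$ is determined by its kernels.

\begin{lem}\label{lem:key}
Let $\fN$ be the derivation with $\fN\phi=(2\vartheta-1)\phi$. For all $m\ge0$, $t\geq0$, $\kappa\in\{g,h\}$ and all singlets $v$:
\begin{itemize}
\item[(A)] $[\fP_tF]_m\le\re^{-mt}\,[F]_m$,
\item[(B)] $[\fB_\kappa(v,F)]_m\le CN^{-1}\sum_{j+k=m+2}jk\,[v]_j\,[F]_k$,
\item[(C)] $[\fN F]_m+[\fD_hF]_m\le C\big(m\,[F]_m+(m+1)\,[F]_{m+1}\big)$.
\end{itemize}
\end{lem}

\begin{proof}
(A) The map $f(s,k)\mapsto1_{s\ge\re^t}\,\re^{2t}f(\re^{-t}s,\re^tk)$ is an isometry of $\mathfrak h$ whose adjoint sends $u_x$ to $\re^{-t}u_{\re^{-t}x}$. Let $\mathcal I_t$ be its second quantization and put $\fE_tb:=\mathcal I_t^*b\,\mathcal I_t$. This contraction is the conditional expectation onto the scales above $\re^t$, followed by a rescaling. It maps a normal ordered product of fields $\Psi(x)$ to the normal ordered product of the fields $\re^{-t}\Psi(\re^{-t}x)$. Hence $\fA\fP_t=(\fE_t\otimes\fS_t)\fA$. The map $\fS_t$ multiplies the total mass of a kernel of degree $m$ by $\re^{-mt}$ and does not increase diameters.

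(B) The shift commutes with contractions, so $\fA\Gamma_\kappa(\tau_yv,F)=\Gamma_\kappa(\fA\tau_yv,\fA F)$. The kernels of $\fA\tau_yv$ are unitary conjugates of translates of those of $\fA v$. Row permutations, column permutations and charge conjugation generate a finite group that acts transitively, up to signs, on the $N$ components. Averaging a representative of $(\fA v)^j$ over this group does not increase its norm. After averaging, each value of the first index carries the fraction $1/N$ of the norm. That index is fixed by the index of $F$ with which it is contracted, and there are $jk$ choices of the contracted pair. Finally,
\[
 \operatorname{diam}\{0,z_1,\dots,z_k,x_1+y,\dots,x_j+y\}\le
 \operatorname{diam}\{0,z\}+|x_1+y-z_1|+\operatorname{diam}\{0,x\},
\]
so the integral over $y$ contributes $\int|\kappa(y)|(1+|y|)^p\,\rd y$.

(C) The functional $\fA\fN F$ is obtained from $\fA F$ by replacing one field $\phi$ by $(2\vartheta-1)(\phi+\Psi)$. This gives the first bound. For the second, note that $\fA F$ depends only on $\Psi+\phi$. Therefore $2\fA\fD_hF$ is obtained from $\fA F$ by contracting one field $\phi$ with one field $\Psi$. Let $w_x:=2(1-\vartheta(k))u_x$, so that $\langle w_x,u_y\rangle=h(x-y)$. The sum of the contractions of $\phi_i(x)$ with all fields $\Psi$ in an element of $\sF$ is the graded commutator of that element with $\sum_j\Omega_{ij}a(w_x\otimes e_j)$. This map has norm at most $2\|w_x\|\le C$, whatever the number of fields $\Psi$. There are $m+1$ choices of the field $\phi$.
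\end{proof}

\section{Local part and remainder}\label{sec:local}

In this section we isolate the slowly decaying local terms and study linear perturbations of $\fP_t$. The \emph{dimension} of a monomial in the fields at the origin is the number of fields plus the number of derivatives.

\begin{dfn}
Let $j\in\{1,\dots,6\}$. To obtain $\Pi_jF$, expand the Fourier transforms of the kernels of $\re^{\fD_G}F$ at $k=0$, keep the monomials of dimension less than $j$, and Wick order the result. We write $\fc_0F$ for the constant $\Pi_1F$.
\end{dfn}

\begin{lem}\label{lem:taylor}
Let $p\ge6$. The projections $\Pi_j$ commute with $\fP_t$, and
\[
 \|\Pi_jF\|\le C\|F\|,\qquad\|\fP_t(1-\Pi_j)F\|\le C\re^{-jt}\|F\|.
\]
\end{lem}

\begin{proof}
The first two claims follow from the definitions and Lemma~\ref{lem:compare}. For the last one we may assume $t\ge1$. Put $\tilde F=\re^{\fD_G}F$. By Lemma~\ref{lem:compare} it suffices to bound the $|\cdot|_{\rho+1,p}$ norm of $\fS_t$ applied to the Taylor remainder of $\tilde F$ by $C\re^{-jt}|\tilde F|_{\rho,p}$. In degree $m\ge j$ we gain the factor $(2\re^{-t})^m\le(2\re^{-t})^j$. In degree $m<j$ the rescaled remainder is represented by $\re^{-mt}\int\tilde F^m(x)R_{\re^{-t}x}\,\rd x$. Here $R_z$ is $\chi^{\otimes m}(z-\cdot)$ minus its Taylor polynomial in $z$ of degree $j-m-1$. The weighted $L^1$ norm of $R_z$ is at most $C|z|^{j-m}(1+|z|)^{p-j+m}$, which gives the claim.
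\end{proof}

\begin{lem}\label{lem:linear}
Let $\fW_t:\sA^+_{\rho,p}\to\sA_{\rho,p}$ depend continuously on $t$ and satisfy $\|\fW_tF\|\le\varepsilon\|F\|'$ with $\varepsilon\le1/2$.
\begin{itemize}
\item[(A)] For integrable $Y$ and given $F_s$, the equation $\dot F_t=(\fL_0+\fW_t)F_t+Y_t$ has a unique mild solution with $\|F_t\|'$ locally integrable, and
\[
 \|F_t\|+\frac12\int_s^t\|F_r\|'\,\rd r\le\|F_s\|+\int_s^t\|Y_r\|\,\rd r.
\]
For $Y=0$ we write $F_t=\fU_{t,s}F_s$.
\item[(B)] If $\tilde\fW_t$ is another such family and $\|(\fW_r-\tilde\fW_r)F\|\le\varepsilon'\|F\|'$ for $r\ge s$, then $\|\fU_{t,s}-\tilde\fU_{t,s}\|\le2\varepsilon'$.
\item[(C)] Let $p\ge6$. Let $\sY\subset\sX$ be closed subspaces preserved by $\fP_t$ and $\fW_t$ such that $\Pi_j\sX\subset\sY$. If $\varepsilon$ is smaller than a constant independent of $n$, then the norm of $\fU_{t,s}$ on $\sX/\sY$ is at most $C\re^{-(j-1/2)(t-s)}$.
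\end{itemize}
\end{lem}

\begin{proof}
Suppose first that $\fW=0$. Lemma~\ref{lem:key}~(A) and the identity $\re^{-mt}+m\int_0^t\re^{-mr}\rd r=1$ give the bound in~(A) with $1$ in place of $\frac12$. In general, the equation for the additional source $\fW_tF_t\in L^1([s,\infty);\sA_{\rho,p})$ is therefore a contraction, and (A) follows. Item~(B) is (A) applied to the difference of two solutions. For~(C), Lemma~\ref{lem:taylor} and~(B) bound the norm of $\fU_{s+T,s}$ on $\sX/\sY$ by $C\re^{-jT}+2\varepsilon$. Choose $T$ large and then $\varepsilon$ small, and iterate.
\end{proof}

\begin{dfn}
Let $\sV\subset\sA$ be the space of $O(4)$ invariant singlets and put $\Pi:=\Pi_6$. By the first fundamental theorem of invariant theory, for $v\in\sV$ we have
\[
 \Pi v=\fc_0v+(\fc_Qv)\,\wick{Q_1}+(\fc_Ev)\,\wick E+(\fc_\partial v)\,\wick{\partial^2Q_1}
 +(\fc_1v)\,\wick{Q_1^2}+(\fc_2v)\,\wick{Q_2}.
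\]
This defines the functionals $\fc$. We set $\sR:=\bC\,\wick{Q_1}\oplus(\sV\cap\ker\Pi)$ and $\fL:=4+\fL_0$.
\end{dfn}

\begin{rem}\label{rem:coeff}
The quadratic terms above have norm $O(N)$ and the quartic ones have norm $O(N^2)$. Each quadratic coefficient occurs in at least $n^2$ components of the kernel. For $a\ne c$ and $b\ne d$ the monomial $\bar\psi_{ba}\psi_{ab}\bar\psi_{dc}\psi_{cd}$ occurs only in $Q_1^2$, and $\bar\psi_{ba}\psi_{ad}\bar\psi_{dc}\psi_{cb}$ occurs only in $Q_2$. Hence
\[
 |\fc_Qv|+|\fc_Ev|\le CN^{-1}\|v\|,\qquad|\fc_1v|+|\fc_2v|\le CN^{-2}\|v\|.
\]
\end{rem}

\begin{dfn}
For a weight $\varpi:[0,\infty)\to(0,\infty)$ and a continuous curve $v$ in $\sV$ we set
\[
 \VERT v_\varpi:=\frac1N\sum_m(1+m)\sup_{t\ge0}\frac{[v_t]_m}{\varpi(t)},\qquad
 \VERT v^-_\varpi:=\frac1N\sum_m\sup_{t\ge0}\frac{[v_t]_m}{\varpi(t)}.
\]
We omit $\varpi$ if $\varpi=1$, and we regard elements of $\sV$ as constant curves.
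\end{dfn}

\begin{lem}\label{lem:hyperbolic}
The operator $\fL$ is invertible on $\sR$ and $\VERT{\fL^{-1}Y}\le C\VERT Y^-$. Suppose that $\varpi$ is non-increasing and $\re^{t/2}\varpi(t)$ is non-decreasing. Then the equation $\dot w=\fL w+Y$ in $\sR$, with $(1-\Pi)w_0$ prescribed, has a unique bounded mild solution, and
\[
 \VERT w_\varpi\le C\big(\VERT{(1-\Pi)w_0}/\varpi(0)+\VERT Y^-_\varpi\big).
\]
\end{lem}

\begin{proof}
On $\wick{Q_1}$ we have $\fL=2$, and we integrate backwards from $t=\infty$. On $\ker\Pi$ we integrate forwards, and $\fL^{-1}=-\int_0^\infty\re^{4t}\fP_t\,\rd t$. For $m\ge6$ we use $[\re^{4t}\fP_tF]_m\le\re^{(4-m)t}[F]_m$, so the time integral gains a factor $C/m$. For $m\le5$ we use $[\re^{4t}\fP_tF]_m\le C\re^{-2t}\|F\|$, which is Lemma~\ref{lem:taylor}.
\end{proof}

\section{Polchinski equation with anomalous dimension}\label{sec:flow}

In this section we add to the Polchinski equation the generator of a change of variables that rescales the field.

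\begin{dfn}\label{dfn:Z}
Let $\pi_i(x)$ be the odd derivation with $\pi_i(x)\phi_j(y)=\Omega_{ij}\delta(x-y)$. It is to be smeared with functions whose Fourier support lies in $\bB$. Identifying $\phi$ with left multiplication, we set
\[
 \fa:=\phi+H\pi,\qquad\fb:=-\partial^2\phi-\vartheta\pi.
\]
For an affine function $\sigma$, the operator $\fZ_\sigma$ is $\sum_{i,j}\Omega_{ij}\int\sigma\,\fb_i\fa_j$ with every $\pi$ moved to the right and the resulting constant dropped. Explicitly,
\begin{equation}\label{eq:Z}
 \fZ_\sigma=-2\int\sigma(y)\,\tau_yE\,\rd y+\fN_\sigma+\fD_{h_\sigma},
\end{equation}
where $\fN_\sigma$ is the derivation with $\fN_\sigma\phi=(\vartheta\sigma+H\sigma\partial^2)\phi$, and $h_\sigma=\vartheta\sigma H+H\sigma\vartheta$. In particular $\fN_1=\fN$ and $h_1=h$.
\end{dfn}

\begin{rem}\label{rem:ab}
We have $\{\fa_i(x),\fb_j(y)\}=\Omega_{ij}\delta(x-y)$ and $\{\fa,\fa\}=\{\fb,\fb\}=0$. Hence $[\fZ_\sigma,\fa]=\sigma\fa$ and $[\fZ_\sigma,\fb]=-\sigma\fb$. Conversely $\phi=\vartheta\fa+H\fb$ and $\pi=-\partial^2\fa-\fb$. Since $\fb=-\partial^2(\phi-G\pi)$, integration by parts shows that the range of $\fb$ has zero Gaussian expectation.
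\end{rem}

The flow that we study is $\partial_t\re^{V_t}=(\fL_0-\gamma_t\fZ_1)\re^{V_t}$, up to field independent terms in $V_t$. For $V_t=\int\tau_yv_t\,\rd y$ it is implied by
\begin{equation}\label{eq:flow}
 \dot v=\fL v+\fM_0(v)-\gamma\,\fM_1(v)+2\gamma E\quad\text{modulo the span of $1$ and $\partial^2Q_1$},
\end{equation}
where $\fM_0(v):=\frac12\fB_g(v,v)$ and $\fM_1(v):=(\fN+\fD_h)v+\frac12\fB_h(v,v)$. We choose $\gamma$ so that no term $\wick E$ is generated.

\begin{dfn}
We set
\[
 \gamma(v):=-\frac{\fc_E\fM_0(v)}{2-\fc_E\fM_1(v)},\qquad\fM(v):=\fM_0(v)-\gamma(v)\fM_1(v),
\]
and $\fM_\sR(v):=(\fc_Q\fM(v))\,\wick{Q_1}+(1-\Pi)\fM(v)$. For $\lambda\in\bC^2$ let $U_\lambda:=\lambda_1Q_1^2+\lambda_2Q_2$.
\end{dfn}

A curve $v=\wick{U_\lambda}+r$ with $r\in\sR$ solves~\eqref{eq:flow} with $\gamma=\gamma(v)$ provided that
\begin{equation}\label{eq:system}
 \dot\lambda_j=\fc_j\fM(v)\quad(j=1,2),\qquad\dot r=\fL r+\fM_\sR(v).
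\end{equation}
The second equation is understood in the mild sense. Mild solutions are differentiable in the kernel norms with smaller $\rho$ and $p$, because $\fL_0$ is bounded at the cost of lowering these indices.

\begin{lem}\label{lem:analytic}
There is $c>0$, independent of $n$, such that $\gamma$, $N\fc_j\fM$ and $\fM_\sR$ are analytic on the ball $\VERT v<c$, vanish to second order at $0$, and are bounded uniformly in $n$. Here $\fM_\sR$ is measured in $\VERT\cdot^-$. The same holds when these maps act pointwise on curves.
\end{lem}

\begin{proof}
Take the supremum over $t$ in Lemma~\ref{lem:key}~(B), (C), sum over $m$, and use Remark~\ref{rem:coeff}. The projection $\Pi$ only affects degrees $m\le4$.
\end{proof}

\section{Beta function}\label{sec:beta}

In this section we solve~\eqref{eq:system} up to order ten in $\lambda$.

\begin{dfn}\label{dfn:normal}
We define polynomials $r[\lambda]=\sum_{k=2}^{10}r^{(k)}$ and $\beta(\lambda)=\sum_{k=2}^{10}\beta^{(k)}$, where the upper index is the degree in $\lambda$, and put $v[\lambda]:=\wick{U_\lambda}+r[\lambda]$. Recursively, $\beta_j^{(k)}$ is the part of degree $k$ of $\fc_j\fM(v[\lambda])$, and $\fL r^{(k)}$ is the part of degree $k$ of
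\[
 \beta(\lambda)\cdot\nabla_\lambda r[\lambda]-\fM_\sR(v[\lambda]).
\]
We denote by $\gamma^{(k)}$ the part of degree $k$ of $\gamma(v[\lambda])$.
\end{dfn}

Only the $r^{(j)}$ with $j<k$ enter at step $k$. By Lemmas~\ref{lem:hyperbolic} and~\ref{lem:analytic},
\begin{equation}\label{eq:crude}
 \VERT{r^{(k)}}+N|\beta^{(k)}|+|\gamma^{(k)}|\le C(N|\lambda|)^k,\qquad k\le10.
\end{equation}
We now improve these bounds.

\begin{dfn}
A trace monomial of type $(q,m)$ is a product of $q$ traces of the form $\tr(\bar\psi(x_1)\psi(x_2)\cdots\bar\psi(x_{2j-1})\psi(x_{2j}))$, with $2m$ fields in total, integrated against a scalar kernel that does not depend on $n$. A functional is \emph{regular} if it is a linear combination of a fixed finite set of trace monomials with coefficients $O(n^{2-q-m})$.
\end{dfn}

\begin{lem}\label{lem:planar}
Let $k\le10$. As polynomials in $(n^2\lambda_1,n\lambda_2)$, the functions $n^2\beta^{(k)}_1$, $n\beta^{(k)}_2$ and $\gamma^{(k)}$ have coefficients $O(1)$, and $r^{(k)}$ has regular coefficients.
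\end{lem}

\begin{proof}
A contraction between two traces merges them, $\tr(A\psi)\tr(\bar\psi B)\mapsto\tr(AB)$. For a matrix $A$ with even entries, a contraction within a trace acts by $\psi A\bar\psi\mapsto\tr A$ or by $\bar\psi A\psi\mapsto-\tr A$. If $A$ is not the empty word, the minus sign is absorbed when $\tr A$ is rotated to begin with $\bar\psi$. Thus the trace splits in two, and an empty trace has the value $n$ for $\psi\bar\psi$ and $-n$ for $\bar\psi\psi$.

Splitting leaves $q+m$ unchanged, each empty trace then lowers $q$ by one, and merging lowers $q+m$ by two. Hence $\fD_\kappa$ and $\fB_\kappa$ preserve regularity. The maps $\fN$, $\fS_t$ and the Taylor projections act only on the scalar kernels, so $\fN$, $\Pi$ and $\fL^{-1}$ preserve it too. The functionals $Q_1$, $E$, $n^{-2}Q_1^2$ and $n^{-1}Q_2$ are regular. For regular $v\in\sV$ the numbers $\fc_Qv$, $\fc_Ev$, $n^2\fc_1v$ and $n\fc_2v$ are $O(1)$. The lemma follows by induction on $k$.
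\end{proof}

For polynomials in a constant field, let $\fD$ be the contraction with $\kappa=1$. Let $F\star_jF'$ be the sum over all ways of contracting $j$ fields of $F$ with $j$ fields of $F'$. The rules in the last proof give
\[
 \fD Q_1=-n^2,\quad\fD Q_2=0,\quad\fD Q_3=3Q_1^2,\quad\fD Q_4=8Q_1Q_2,\quad Q_j\star_1Q_k=2jk\,Q_{j+k-1}.
\]
From the recursion $j\,F\star_jF'=\fD(F\star_{j-1}F')-\fD F\star_{j-1}F'-F\star_{j-1}\fD F'$ we obtain
\begin{equation}\label{eq:table}
\begin{gathered}
 Q_1^2\star_2Q_1^2=4(4-n^2)Q_1^2,\qquad Q_1^2\star_2Q_2=12Q_2,\qquad Q_2\star_2Q_2=12Q_1^2,\\
 Q_1^2\star_3Q_1^2=Q_2\star_3Q_2=8(1-n^2)Q_1,\qquad Q_1^2\star_3Q_2=Q_1^2\star_4Q_2=0,\\
 Q_3\star_2Q_2=36Q_1Q_2,\qquad Q_3\star_3Q_2=12(3-n^2)Q_2,\qquad Q_2\star_4Q_2=2n^2(n^2-1).
\end{gathered}
\end{equation}

\begin{lem}\label{lem:twoloop}
With $I=1/(8\pi^2)$ we have
\begin{gather*}
 \beta_1^{(2)}=2I\big((4-n^2)\lambda_1^2+3\lambda_2^2\big),\qquad\beta_2^{(2)}=12I\lambda_1\lambda_2,\qquad
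 \gamma^{(2)}=\tfrac12I^2(1-n^2)(\lambda_1^2+\lambda_2^2),\\
 \beta_2^{(3)}=6I^2(5-n^2)\lambda_2^3+O(n^2)\,\lambda_1^2\lambda_2.
\end{gather*}
\end{lem}

\begin{proof}
The functionals $\fc_1,\fc_2,\fc_E$ vanish on $\sN$, so we may compute with integrated densities. We use Wick ordered kernels. Then $\Gamma_g$ is the sum over all contractions with $j\ge1$ lines $G$, with the derivation $\mathfrak d$ defined by $\mathfr d G=g$ applied to the product of the lines.

\emph{Second order.} Write $G(x)=f(|x|)/(4\pi^2|x|^2)$. Then $f(0)=0$, $f(\infty)=1$ and $g(x)=|x|f'(|x|)/(4\pi^2|x|^2)$. Radial integration gives
\[
 \int\mathfrak d(G^2)\,\rd x=I,\qquad\int|x|^2\,\mathfrak d(G^3)\,\rd x=2I^2.
\]
Hence $U_{\beta^{(2)}}=\frac12I\,U_\lambda\star_2U_\lambda$. By~\eqref{eq:table} the term with three lines is
\[
 4(1-n^2)(\lambda_1^2+\lambda_2^2)\iint\mathfrak d(G^3)(x-y)\,\tr\bar\psi(x)\psi(y)\,\rd x\,\rd y.
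\]
The second order Taylor term of the double integral is $-\frac18\cdot2I^2\int\tau_xE\,\rd x$. This proves the first three formulas.

Let $B$ be the Fourier transform of $G^2$. We regard $B$ and $\vartheta$ as functions of $s=\log|k|$. Then $\mathfrak d$ acts on both as $-\partial_s$, and $\rd k/((2\pi)^4|k|^4)$ becomes $I\,\rd s$. The mean of $|q+k|^{-2}$ over a sphere $|q|=\mathrm{const}$ is $\max(|q|,|k|)^{-2}$. Therefore $B=B_0+o(1)$ as $k\to0$, where
\[
 B_0(s):=I\big(\tfrac12+\bar s-s\big),\qquad\bar s:=-\int s\,(\vartheta^2)'\,\rd s.
\]
In $r^{(2)}$ the terms with six and four fields are $\frac12U_\lambda\star_1U_\lambda$ and $\frac12U_\lambda\star_2U_\lambda$, each multiplied by a function of the momentum $k$ transferred between the two vertices. By the integral formula for $\fL^{-1}$, these functions are
\[
 \int_0^\infty\re^{-2t}\hat g(\re^{-t}k)\,\rd t=\hat H(k)\qquad\text{and}\qquad
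 \int_{-\infty}^s(-B'-I)\,\rd s'=B_0-B.
\]
Both vanish at $k=0$.

\emph{Third order.} The term $-\gamma\fM_1$ contributes $-4\gamma^{(2)}\lambda$ to $\beta^{(3)}$. The other contributions come from joining a third vertex to $r^{(2)}$ and setting the four external momenta to zero. The quadratic part of $r^{(2)}$ does not contribute, because $\hat g(0)=0$. If all new lines end at the same vertex of $r^{(2)}$, the transferred momentum is zero and the contribution vanishes.

What is left is the triangle with one doubled side. Let $\Theta(U_\lambda)$ be the sum over all contractions that realize this graph on three labeled copies of $U_\lambda$, with the doubled side fixed. The triangle arises in two ways from the term with six fields and in one way from the term with four fields. Its contribution is $\frac12J\,\Theta(U_\lambda)$, where
\begin{align*}
 J&=\int\big(2\hat H\,\mathfrak d(\hat GB)+(B_0-B)\,\mathfrak d(\hat G^2)\big)\frac{\rd k}{(2\pi)^4}
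 =-I\int\big(2(1-\vartheta)(\vartheta B)'+(B_0-B)(\vartheta^2)'\big)\rd s\\
 &=-I\int B_0\,(\vartheta^2)'\,\rd s=\tfrac12I^2.
\end{align*}
In the third equality we integrated the first term by parts.

Sorting the contractions by their graphs gives $(U\star_1U)\star_3U=2\Theta(U)+U\star_1(U\star_3U)$ for every quartic $U$. By~\eqref{eq:table},
\[
 \Theta(Q_2)=\tfrac12\big(96(3-n^2)-32(1-n^2)\big)Q_2=32(4-n^2)Q_2.
\]
Thus the coefficient of $\lambda_2^3$ in $\beta^{(3)}_2$ is $8I^2(4-n^2)-2I^2(1-n^2)=6I^2(5-n^2)$.

By the transposition in Remark~\ref{rem:sym}, $\beta_2$ is odd in $\lambda_2$, so the only other monomial is $\lambda_1^2\lambda_2$. The triangle with a doubled side has no two edge-disjoint cycles. It therefore carries at most one closed loop of row indices and one of column indices, and all coefficients of $\Theta(U_\lambda)$ are $O(n^2)$. The same is true for those of $\gamma^{(2)}$.
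\end{proof}

From now on $\xi_j:=\lambda_j/\bar\lambda_j$ and $b_j(\xi):=\beta_j(\lambda)/\bar\lambda_j$. Note that $\bar\lambda_1=6/(In^4)$ and $\bar\lambda_2=2\sqrt3/(In^3)$. For bounded $\xi\in\bC^2$ both $n^2\lambda_1$ and $n\lambda_2$ are $O(n^{-2})$, so Lemmas~\ref{lem:planar} and~\ref{lem:twoloop} give
\begin{equation}\label{eq:b}
\begin{gathered}
 b_1(\xi)=12n^{-2}\big(\xi_2^2-\xi_1^2+O(n^{-2})\big),\qquad
 b_2(\xi)=72n^{-4}\big(\xi_1\xi_2-\xi_2^3+O(n^{-2})\big),\\
 \textstyle\sum_{k\le10}\gamma^{(k)}=-6n^{-4}\xi_2^2+O(n^{-6}).
\end{gathered}
\end{equation}
By the Cauchy estimate the derivatives of the error terms obey the same bounds.

\section{Fixed point problem}\label{sec:fixed}

In this section we construct the fixed point of~\eqref{eq:system} and the trajectories that start from local potentials.

\begin{thm}\label{thm:fixed}
There exists $\delta>0$ such that the following holds for all large $n$.
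\begin{itemize}
\item[(A)] The system~\eqref{eq:system} has a real stationary solution $v_*=v[\lambda_*]+\varrho_*$ with $\xi_*=(1,1)+O(n^{-2})$ and $\VERT{\varrho_*}\le Cn^{-11}$. Moreover $\gamma_*:=\gamma(v_*)=-6n^{-4}+O(n^{-6})$.
\item[(B)] For every real $\lambda$ with $|\xi_j-1|\le\delta$ there exist $\nu\in\bR$ and a real solution $(v_t)_{t\ge0}$ of~\eqref{eq:system} such that $v_0-U_\lambda-\nu Q_1$ is a constant, $\VERT v\le C/n$ and $\VERT{v_t-v_*}\le C\re^{-t/n^4}$.
\end{itemize}
\end{thm}

\begin{proof}
Substituting $v=v[\lambda]+\varrho$ with $\varrho\in\sR$ turns~\eqref{eq:system} into
\begin{equation}\label{eq:reduced}
 \dot\xi=b(\xi)+Y_1(\xi,\varrho),\qquad\dot\varrho=\fL\varrho+Y_2(\xi,\varrho),
\end{equation}
where
\[
 (Y_1)_j=\frac{\fc_j\fM(v)-\beta_j(\lambda)}{\bar\lambda_j},\qquad
 Y_2=\fL r[\lambda]+\fM_\sR(v)-\sum_j(\fc_j\fM(v))\,\partial_{\lambda_j}r[\lambda].
\]
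Let $|\xi_j|\le3$ and $\VERT\varrho\le1/n$. Then $N|\lambda|\le C/n$, and $1/(N\bar\lambda_j)\le Cn^2$. At $\varrho=0$ both maps vanish to order eleven in $\lambda$ by Def.~\ref{dfn:normal}. Lemma~\ref{lem:analytic} and~\eqref{eq:crude} therefore give
\begin{equation}\label{eq:Ybounds}
\begin{aligned}
 |Y_1(\xi,0)|&\le Cn^{-9},&\qquad|\partial_\varrho Y_1(\xi,\varrho)\,w|&\le Cn\,\VERT w,\\
 \VERT{Y_2(\xi,0)}^-&\le Cn^{-11},&\VERT{\partial_\varrho Y_2(\xi,\varrho)\,w}^-&\le Cn^{-1}\VERT w.
\end{aligned}
\end{equation}
By the Cauchy estimate, the $\xi$-derivatives of these four quantities obey the same bounds for $|\xi_j|\le2$. All the bounds hold for curves as well. They remain true when the increments of $\xi$ and $\varrho$ carry weights, because the derivatives are linear in the increments and act pointwise in $t$. All maps preserve real kernels.

(A) By Lemma~\ref{lem:hyperbolic} the equation $\varrho=-\fL^{-1}Y_2(\xi,\varrho)$ is a contraction. Its solution is analytic in $\xi$ and has norm $O(n^{-11})$. By~\eqref{eq:b} the remaining equation $b+Y_1=0$ reads
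\[
 \xi_2^2-\xi_1^2=O(n^{-2}),\qquad\xi_1\xi_2-\xi_2^3=O(n^{-2})
\]
with analytic right-hand sides. At $(1,1)$ the left-hand side vanishes and has the invertible Jacobian $\left(\begin{smallmatrix}-2&2\\1&-2\end{smallmatrix}\right)$. This gives a real solution $\xi_*$. The formula for $\gamma_*$ follows from~\eqref{eq:b} and Lemma~\ref{lem:analytic}.

(B) Equip $\bR^2$ with the norm $|\xi|:=\max(\frac23|\xi_1|,|\xi_2|)$. In this norm the logarithmic norm of a matrix $(M_{ij})$ is $\max(M_{11}+\frac23|M_{12}|,\,M_{22}+\frac32|M_{21}|)$. For the leading part of $\nabla b(1,1)$ it equals $\max(-8n^{-2},-36n^{-4})$. Hence the logarithmic norm of $\nabla b$ is at most $-3n^{-4}$ on a ball around $(1,1)$ whose radius does not depend on $n$.

Let
\[
 \varpi(t):=\re^{-t/2}+n^{-4}\re^{-t/n^4},\qquad\text{so that}\qquad\int_0^\infty\varpi\,\rd t=3.
\]
Consider the real curves $w$ in $\sR$ with $\VERT w_\varpi\le n^{-3/2}$. Let $\xi,\xi'$ solve the first equation in~\eqref{eq:reduced} with $\varrho=\varrho_*+w$ and $\varrho=\varrho_*+w'$, respectively. As long as they stay in the above ball, \eqref{eq:Ybounds} bounds the upper right derivative of $|\xi-\xi'|$ by
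\[
 \big(-2n^{-4}+Cn^{-1/2}\varpi\big)|\xi-\xi'|+Cn\,\varpi\,\VERT{w-w'}_\varpi.
\]
By the Gr\"onwall inequality,
\begin{equation}\label{eq:gronwall}
 |\xi_t-\xi'_t|\le\big(2|\xi_0-\xi_0'|+Cn\,\VERT{w-w'}_\varpi\big)\re^{-t/n^4}.
\end{equation}
Taking $w'=0$ and $\xi'=\xi_*$ shows that, for small $\delta$, the solution $\xi^w$ with the prescribed initial value never leaves the ball.

Let $\Phi(w)$ be the solution provided by Lemma~\ref{lem:hyperbolic} for the source $Y_2(\xi^w,\varrho_*+w)-Y_2(\xi_*,\varrho_*)$ and the initial datum $-(1-\Pi)(r[\lambda]+\varrho_*)$, where $\lambda$ is the bare coupling. The datum is $O(n^{-2})$ by~\eqref{eq:crude}. Since $\re^{-t/n^4}\le n^4\varpi(t)$, the source at $w=0$ has $\VERT\cdot^-_\varpi$ norm $O(n^{-7})$. Thus $\VERT{\Phi(0)}_\varpi\le Cn^{-2}$. By~\eqref{eq:Ybounds} and~\eqref{eq:gronwall},
\[
 \VERT{\Phi(w)-\Phi(w')}_\varpi\le C\big(n^{-1}+(n^{-7}+n^{-5/2})\,n\big)\VERT{w-w'}_\varpi.
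\]
So $\Phi$ is a contraction of the ball of radius $n^{-3/2}$. Its fixed point gives a solution of~\eqref{eq:reduced} with the stated bounds. The choice of the initial datum means that $(1-\Pi)v_0=0$. Hence $v_0-\wick{U_\lambda}$ is a multiple of $\wick{Q_1}$, and undoing the Wick ordering determines $\nu$.
\end{proof}

\section{Infinite volume limit}\label{sec:volume}

In this section we relate the trajectory from Theorem~\ref{thm:fixed}~(B) to the Berezin integral~\eqref{eq:model}, with the parameters $\lambda$ and $\nu$ given there.

\begin{dfn}\label{dfn:state}
Let $\gamma_t:=\gamma(v_t)$, $g_t:=g-\gamma_th$ and
\[
 \fW_t:=\fB_{g_t}(v_t,\cdot)-\gamma_t(\fN+\fD_h).
\]
By Lemma~\ref{lem:key} we have $\|\fW_tF\|\le Cn^{-1}\|F\|'$ in every space $\sA_{\rho,p}$. With $\fU_{t,s}$ as in Lemma~\ref{lem:linear} we set
\[
 \omega_s(F):=\lim_{t\to\infty}\fc_0\fU_{t,s}F.
\]
The corresponding objects for $v_*$ are denoted by $\fW_*$, $\fU_t$ and $\omega_*$.
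\end{dfn}

The limit exists because $\fc_0\fP_t=\fc_0$ and $\|\fU_{t,s}F\|'$ is integrable in $t$. The functionals $\omega_s$ have norm one, $\omega_s(1)=1$, and $\omega_t\fU_{t,s}=\omega_s$. They are invariant under $O(4)$ and under the symmetries in Def.~\ref{dfn:sym}. By Lemma~\ref{lem:linear}~(B), and by Lemma~\ref{lem:linear}~(C) with $\sY$ the constants and $p\geq6$,
\begin{equation}\label{eq:state}
 \|\omega_t-\omega_*\|\le C\re^{-t/n^4},\qquad\|\fU_{t,0}F-\omega_0(F)\|\le C\re^{-t/2}\|F\|.
\end{equation}

\begin{thm}\label{thm:volume}
For all $\ell\ge1$ we have $\langle\re^V\rangle_\ell\ne0$ and $|\mu_\ell(F)-\omega_0(F)|\le C\ell^{-1/2}\|F\|$.
\end{thm}

\begin{proof}
\emph{Norms on the torus.} Let $\sG_\ell$ be the finite-dimensional Grassmann algebra generated by the Fourier modes in $\bB\cap(2\pi/\ell)\bZ^4$. Substituting a periodic field maps functionals to $\sG_\ell$. Let $\Psi^\ell$ be defined like $\Psi$, with the integral over $k$ replaced by the sum in the definition of $G^\ell$. We use it in Def.~\ref{dfn:norm} with $\rho=2$, $p=0$ and kernels on the torus, and mark the resulting seminorms on $\sG_\ell$ by an upper index $\ell$. As in Lemma~\ref{lem:compare},
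\begin{equation}\label{eq:restrict}
 [F]^\ell_m\le2^{-m}|F|_{5,0}.
\end{equation}
For $\kappa\in\{g,h\}$ the periodization $\kappa^\ell$ is bounded uniformly in $\ell\ge1$, and
\begin{equation}\label{eq:per}
 |\kappa^\ell(x)-\kappa(x)|\le C\ell^{-10}(1+|x|)^{10}.
\end{equation}

Put $\ell_t:=\re^{-t}\ell$ for $0\le t\le t_1:=\log\ell$. Below, an object at time $t$ lives on the torus of side $\ell_t$, and the upper index $\ell$ refers to that torus. The periodic version of $\fP_{t-s}$ maps $\sG_{\ell_s}$ to $\sG_{\ell_t}$ and preserves Gaussian expectations. In the original units the evolution equations below are ordinary differential equations. At finitely many times a mode leaves $\bB$ and is set to zero, which is harmless because its covariance already vanishes.

The proofs of Lemma~\ref{lem:key}~(A), (C) apply on the torus without change, and so does that of Lemma~\ref{lem:linear}~(A). The proof of Lemma~\ref{lem:key}~(B) gives the same bound for $\Gamma_{\kappa^\ell}(R,F)$ when $R$ is a singlet. Let $V^\ell_t:=\int_{[0,\ell_t]^4}\tau_yv_t\,\rd y$. On periodic fields, the derivation $\Gamma_{g^\ell_t}(V^\ell_t,\cdot)$ coincides with $\fB_{g_t}(v_t,\cdot)$. It replaces $\phi_i(x)$ by a translate of $\fB_{g_t}(v_t,\phi_i(0))$, whose kernel norm is $O(1/n)$. By~\eqref{eq:restrict}, the periodic version $\fW^\ell_t$ of $\fW_t$ therefore satisfies
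\[
 [\fW_t^\ell F]^\ell_m\le Cn^{-1}\sum_{k\le m+1}2^{k-m}\,k\,[F]^\ell_k.
\]

\emph{The effective potential on the torus.} By~\eqref{eq:flow}, $V^\ell_t$ solves the periodic flow equation up to constants, except that its linear term contains $\fD_{g_t}$ instead of $\fD_{g^\ell_t}$. Hence $V_t^\ell+R_t$ is a solution up to constants if $R_0=0$ and
\[
 \dot R_t=(\fL_0^\ell+\fW^\ell_t)R_t+\tfrac12\Gamma_{g_t^\ell}(R_t,R_t)+\mathcal E_t,\qquad
 \mathcal E_t:=\int_{[0,\ell_t]^4}\tau_y\,\fD_{g_t^\ell-g_t}v_t\,\rd y.
\]
By~\eqref{eq:restrict} and~\eqref{eq:per} we have $[\mathcal E_t]^\ell_m\le C2^{-m}\ell_t^{-6}N/n$. We solve the mild form of this equation for singlets modulo constants, in the norm $N^{-1}\sum_mm\sup_t\ell_t[R_t]^\ell_m$. The time integral gains a factor $1/m$, and $\ell_t\ge1$ is decreasing. Thus the linear term has norm $O(1/n)$, the bilinear term has norm $O(1)$, and the source has norm $O(1/n)$. The Picard iteration converges, and
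\[
 \sum_mm\,[R_t]^\ell_m\le C\ell_t^{-1}N/n.
\]

\emph{Observables.} Let $F_t$ solve $\dot F_t=(\fL^\ell_0+\fW_t^\ell)F_t+\Gamma_{g^\ell_t}(R_t,F_t)$ with $F_0=F$. Then $F_t\,\re^{V_t^\ell+R_t}$ evolves with the generator $\fL_0^\ell-\gamma_t\fZ_1^\ell+c_t$, where the number $c_t$ does not depend on $F$. Under the Gaussian expectation $\fZ^\ell_1$ acts as a constant. For the non-zero modes this follows from Remark~\ref{rem:ab}. The zero mode contributes its number operator, whose range has zero expectation. Consequently,
\[
 \langle F\re^V\rangle_\ell=c\,\big\langle F_{t_1}\,\re^{V^\ell_{t_1}+R_{t_1}}\big\rangle_1,
\]
with $c\ne0$ independent of $F$. On the unit torus the covariance vanishes, so $\langle\cdot\rangle_1$ is the evaluation at $\phi=0$. For $F=1$ we have $F_t=1$. This shows that $\langle\re^V\rangle_\ell\ne0$ and that $\mu_\ell(F)=F_{t_1}|_{\phi=0}$.

The difference $F_t-\fU_{t,0}F$ solves the same equation as $F_t$, with zero initial datum and with the source
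\[
 \big(\fD_{g^\ell_t-g_t}+\Gamma_{g^\ell_t}(R_t,\cdot)\big)\big(\fU_{t,0}F-\omega_0(F)\big).
\]
By~\eqref{eq:state} the periodic norm of the source is at most $C\ell_t^{-1}\re^{-t/2}\|F\|$. Its integral over $[0,t_1]$ is at most $C\ell^{-1/2}\|F\|$. We conclude by Lemma~\ref{lem:linear}~(A) and by~\eqref{eq:state} at $t=t_1$.
\end{proof}

\section{Convergence of Schwinger functions}\label{sec:convergence}

In this section we construct the scaling limit and show that it is not Gaussian. We call a polynomial functional \emph{soft} if its kernels are Schwartz functions with Fourier support in $\{|k|<1\}^m$. The functional of degree $m$ with kernel $\varphi$ is denoted by $F_\varphi$.

\begin{thm}\label{thm:convergence}
Items~(A), (B) and~(C) of Theorem~\ref{thm:main} hold with $\Delta:=1+\gamma_*$ and $Z:=\exp\int_0^\infty(\gamma_t-\gamma_*)\,\rd t$. If $F_\varphi$ is soft, then $\langle S^m,\varphi\rangle=\omega_*(F_\varphi)$.
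\end{thm}

\begin{proof}
(A) Put $\varphi_L:=L^{-4m}\varphi(\cdot/L)$. By Theorem~\ref{thm:volume} the inner limit in Item~(A), tested against $\varphi$, equals
\[
 S_L(\varphi):=(ZL^\Delta)^m\,\omega_0(F_{\varphi_L}).
\]
Contractions with $g$ or $h$ annihilate soft functionals, and on such functionals $\fN$ counts the degree. So on soft functionals of degree $m$ the generator $\fL_0+\fW_t$ equals $-\delta_D-m\gamma_t$. If $F_\varphi$ is soft and $L=\re^t\ge1$, the evolution of $F_{\varphi_L}$ stays soft up to time $t$. Hence
\begin{equation}\label{eq:exact}
 S_L(\varphi)=\exp\Big(m\int_t^\infty(\gamma_s-\gamma_*)\,\rd s\Big)\,\omega_t(F_\varphi),
\end{equation}
which tends to $\omega_*(F_\varphi)$ by~\eqref{eq:state}.

Now let $\varphi$ have Fourier support in $\{|k|<R\}^m$ with $R\ge1$. Then $F_{\varphi_R}$ is soft and $S_L(\varphi)=R^{m\Delta}S_{L/R}(\varphi_R)$, so the limit exists and does not depend on $\lambda$. Moreover $|S_L(\varphi)|\le C_{m,n}R^m\|\varphi\|_{L^1}$ for all $L\ge1$, because the $\omega_t$ have norm one on $\sA_{2,0}$. For $L\ge R$ this follows from~\eqref{eq:exact}, and for $L<R$ from the definition of $S_L$. A dyadic decomposition in frequency shows that the $S_L$ are equicontinuous on the Schwartz space. They converge on a dense subspace, hence in $\sS'$.

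The limit is Euclidean invariant, invariant under the symmetries in Def.~\ref{dfn:sym}, and homogeneous of degree $-m\Delta$.

(B) These symmetries force $S^2$ to have the stated form with a real $c$, since $0<2\Delta<4$. Let $\fR:=\int_0^\infty\fP_t(1-\Pi_1)\,\rd t$. The Duhamel formula and Lemma~\ref{lem:key} give
\begin{equation}\label{eq:neumann}
 \omega_*(F)=\fc_0F+\omega_*(\fW_*\fR F),\qquad\|\fW_*\fR\|\le C/n.
\end{equation}
Fix a real Schwartz function $f\ne0$ with Fourier support in $\{0<|k|<1\}$. By~\eqref{eq:neumann},
\[
 \omega_*(\psi_{11}(f)\bar\psi_{11}(f))=\int f\,(G*f)\,\rd x+O(1/n).
\]
This is positive for large $n$, so $c>0$.

(C) Let $F:=\tr\big((\bar\psi(f)\psi(f))^2\big)$. Since $\fD Q_2=0$, the sum over pairings of $F$ vanishes for every two-point function proportional to $\Omega$. Hence $\fc_0F=0$, and $\omega_*(F)$ is a value of the truncated four-point function. We have $\|F\|\le Cn^4$, so iterating~\eqref{eq:neumann} gives
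\[
 \omega_*(F)=\sum_{k=1}^4\fc_0(\fW_*\fR)^kF+O(1/n).
\]
In $\fW_*$ we replace $v_*$ by $v[\lambda_*]$ and $\gamma_*$ by $\sum_{k\le10}\gamma^{(k)}$. The error is $O(n^{-7})$.

The functional $F/n$ is regular, $\fR$ preserves regularity, and regular constants are $O(n^2)$. By Lemma~\ref{lem:planar} and its proof, the above sum is thus a polynomial of bounded degree in $(n^2\lambda_{*,1},n\lambda_{*,2})$ with coefficients $O(n^3)$. Its terms of degree at least two are $O(1/n)$. Let $G_t$ be the kernel with Fourier transform $\vartheta(\re^tk)/|k|^2$. The linear term is
\[
 \fc_0\fB_g(\wick{U_{\lambda_*}},\fR F)
 =-(U_{\lambda_*}\star_4Q_2)\int_0^\infty\partial_t\int(G_t*f)^4\,\rd x\,\rd t
 =(U_{\lambda_*}\star_4Q_2)\int(G*f)^4\,\rd x.
\]
By~\eqref{eq:table} we obtain
\[
 \omega_*(F)=32\sqrt3\,\pi^2\,n\int(G*f)^4\,\rd x+O(1/n),
\]
which is not zero for large $n$.
\end{proof}

\section{Conformal covariance}\label{sec:conformal}

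In this section we prove the conformal Ward identities, first for the potential $V_*:=\int\tau_yv_*\,\rd y$ and then for the Schwinger functions.

\begin{dfn}
For a conformal Killing field $X$ on $\bR^4$ let $\sigma_X:=\frac14\operatorname{div}X$ and $\cL^\alpha_X:=X\cdot\nabla+\alpha\sigma_X$. Let $\delta_X$ be the derivation with $\delta_X\phi=\cL_X^1\phi$, and set
\[
 g_X(x,y):=\tfrac12(\sigma_X(x)+\sigma_X(y))\,g(x-y),\qquad
 \fq_X:=\delta_X-\fD_{g_X}+\gamma_*\fZ_{\sigma_X}.
\]
We write $D(x):=x$ and $K(x):=2(b\cdot x)x-|x|^2b$, where $b\in\bR^4$ is fixed.
\end{dfn}

\begin{lem}\label{lem:algebra}
We have $[\fq_D,\fq_K]=-\fq_K$ up to a constant. That is, as quadratic expressions in $\phi$ and $\pi$, the two sides have the same kernels.
\end{lem}

\begin{proof}
We have $(X(x)\cdot\nabla_x+X(y)\cdot\nabla_y)|x-y|^2=(\sigma_X(x)+\sigma_X(y))|x-y|^2$, and the transpose of $\cL^1_X$ is $-\cL^3_X$. Since $G$ is radial, it follows that $\cL^1_XG-G\cL^3_X=g_X$. The conformal covariance of the Laplacian, $\partial^2\cL_X^1=\cL_X^3\partial^2$, then gives $\cL^1_XH-H\cL^3_X=-g_X$. Using $[\delta_X,\pi]=\cL^3_X\pi$, $[\fD_{g_X},\phi]=g_X\pi$ and Remark~\ref{rem:ab} we find
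\[
 [\fq_X,\fa]=\cL_X^{1+\gamma_*}\fa,\qquad[\fq_X,\fb]=\cL_X^{3-\gamma_*}\fb.
\]
Since $[\cL^\alpha_K,\cL^\alpha_D]=-\cL^\alpha_K$, the operator $[\fq_D,\fq_K]+\fq_K$ commutes with $\fa$ and $\fb$, and hence with $\phi$ and $\pi$. Its kernels therefore vanish.
\end{proof}

\begin{dfn}
Let $\fT_X:=\delta_X+\gamma_*\fN_{\sigma_X}$ and $\kappa_X:=g_X-\gamma_*h_{\sigma_X}$. We set
\begin{align*}
 \fJ_X&:=\fT_X-\fD_{\kappa_X}-\fB_{\kappa_X}(v_*,\cdot),\\
 a_X&:=-2\gamma_*\sigma_X(0)E+(\fT_X-\fD_{\kappa_X})v_*-\tfrac12\fB_{\kappa_X}(v_*,v_*),\qquad
 A_X:=\int\tau_y\,a_{X(\cdot+y)}\,\rd y.
\end{align*}
An extensive functional such as $A_X$ is considered modulo constants, through its pairings with Schwartz functions with Fourier support in $\bB^m$, $m\ge1$.
\end{dfn}

Formally $\re^{-V_*}\fq_X\re^{V_*}=\fJ_X+A_X$. Note that $\fJ_D=-(\fL_0+\fW_*)$. Represent derivatives by convolution with derivatives of $\chi$. Then the kernels in $\fT_X$ and $\kappa_X$ grow at most quadratically along the diagonal and decay rapidly away from it. So each of the above maps is bounded in the kernel norms, at the cost of an arbitrarily small loss in $\rho$ and a loss of two in $p$. By Lemma~\ref{lem:compare}, all compositions used below take values in $\sA_{6,800}$.

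\begin{lem}\label{lem:WZ}
For all $F\in\sA$,
\begin{align}
 \fJ_DA_K-\fJ_KA_D&=-A_K,\label{eq:WZ1}\\
 [\fJ_D,\fJ_K]F&=-\fJ_KF+\Gamma_{\kappa_D}(A_K,F)-\Gamma_{\kappa_K}(A_D,F).\label{eq:WZ2}
\end{align}
\end{lem}

\begin{proof}
Restrict the integrals over $y$ in $V_*$ and in~\eqref{eq:Z} to $|y|\le R$. Then $\re^{\pm V_*}$ has finite kernel norm, and conjugation gives exactly $\fJ_X+A_X$, with the correspondingly truncated $\fJ_X$ and $A_X$. Conjugate the commutator of the truncated operators $\fq_D$ and $\fq_K$, and apply the result to $1$ and to $F$. For even $A$ we have
\[
 \fJ_X(AF)=(\fJ_XA)F+A\,\fJ_XF-\Gamma_{\kappa_X}(A,F).
\]
This yields~\eqref{eq:WZ1} and~\eqref{eq:WZ2}, with the terms $-A_K$ and $-\fJ_K$ built from the kernels of that commutator.

Every term in these identities is a connected contraction that contains at most three translates of $v_*$. It is attached either to the test function or to $F$. The weights in Def.~\ref{dfn:kernel} bound it by a large negative power of the distances of the translates from the origin, which dominates the polynomial growth of $X$. The sums over degrees converge because of the margin in $\rho$. By dominated convergence we may let $R\to\infty$, and Lemma~\ref{lem:algebra} identifies the limit.
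\end{proof}

\begin{lem}\label{lem:anomaly}
We have $a_K\in\sN$ and $[\fJ_D,\fJ_K]=-\fJ_K$.
\end{lem}

\begin{proof}
The field $X(\cdot+y)$ is the sum of the constant field $X(y)$, a rotation, the field $\sigma_X(y)D$, and the quadratic part $X^{(2)}$ of $X$. For a rotation $a_X$ vanishes, because $v_*\in\sV$. The stationary form of~\eqref{eq:flow} says that $a_D=4v_*+c\,\partial^2Q_1$ up to a constant. Hence, modulo constants,
\[
 \tau_y\,a_{X(\cdot+y)}=\operatorname{div}_y\big(X(y)\,\tau_yv_*\big)
 +c\,\sigma_X(y)\,\partial_y^2\,\tau_yQ_1+\tau_y\,a_{X^{(2)}}.
\]
As $\sigma_X$ is affine, the first two terms are divergences in $y$. They integrate to zero in every expression in Lemma~\ref{lem:WZ}. Thus $A_D=0$ and $A_K=\int\tau_ya_K\,\rd y$.

By the same computation $\fJ_DA_K=\int\tau_y(\fJ_D-4)a_K\,\rd y$. So~\eqref{eq:WZ1} states that $(\fJ_D-3)a_K\in\sN$. Since $\fU_t$ preserves $\sN$ by Remark~\ref{rem:sym}, we get
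\[
 \fU_ta_K=\re^{-3t}a_K\quad\text{modulo }\sN.
\]
The functional $a_K$ belongs to the space $\sX\subset\sA_{6,800}$ of singlets that are odd under $x\mapsto-x$. The local monomials in $\sX$ of dimension less than five are the combinations of the $\partial_\mu Q_1$, which are null. Here the current $\tr(\bar\psi\,\partial_\mu\psi-\partial_\mu\bar\psi\,\psi)$ is excluded by charge conjugation. By Lemma~\ref{lem:linear}~(C) with $j=5$, the norm of $\fU_t$ on $\sX/(\sX\cap\sN)$ is $O(\re^{-9t/2})$. Therefore $a_K\in\sN$.

Finally, $\Gamma_{\kappa_D}(A_K,F)=\fB_{\kappa_D}(a_K,F)=0$, and~\eqref{eq:WZ2} gives the commutator.
\end{proof}

\begin{thm}\label{thm:conformal}
For every conformal Killing field $X$ we have $\sum_{j=1}^m\cL^\Delta_{X,x_j}S^m=0$ in $\sS'(\bR^{4m})$, and Item~(D) of Theorem~\ref{thm:main} holds.
\end{thm}

\begin{proof}
Covariance under similarities was shown in Sec.~\ref{sec:convergence}, and $S^m=0$ for odd $m$. Let $F$ be soft and even. We have $\omega_*\fJ_D=0$, since $\omega_*\fU_t=\omega_*$. By Lemma~\ref{lem:anomaly},
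\[
 \partial_t\big(\re^t\,\omega_*(\fJ_K\fU_tF)\big)
 =\re^t\,\omega_*\big((\fJ_K-\fJ_K\fJ_D)\fU_tF\big)
 =-\re^t\,\omega_*(\fJ_D\fJ_K\fU_tF)=0.
\]
Apply Lemma~\ref{lem:linear}~(C) with $j=2$ to the even functionals modulo constants. Since $\fJ_K1=0$, it gives $\omega_*(\fJ_K\fU_tF)=O(\re^{-3t/2})$. Hence $\omega_*(\fJ_KF)=0$.

Multiplication by a polynomial preserves Fourier supports. So contractions with $\kappa_K$ annihilate soft functionals, and on them $\fJ_K$ is the derivation $\phi\mapsto\cL^\Delta_K\phi$. By Theorem~\ref{thm:convergence} the Ward identity holds on test functions with Fourier support in $\{|k|<1\}^m$. It extends to all Schwartz functions by scaling and density.

It remains to integrate it. Let $\iota(x):=x/|x|^2$ and $f_b(x):=\iota(\iota(x)-b)$. The maps $f_b$, $b\in\bR^4$, form the abelian group generated by the fields $K$. Take a test function supported in a product of small balls, any two of which coincide or have disjoint closures. By the Ward identity, its pairing with
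\[
 \prod_j|f_b'(x_j)|^\Delta\,S^m(f_b(x_1),\dots,f_b(x_m))
\]
is locally constant in $b$ as long as the pole $\iota(b)$ avoids these balls. The set of such $b$ is connected and contains $0$. A partition of unity now gives Item~(D) for $f_b$. Every M\"obius transformation is a similarity, or is a translation followed by some $f_b$ and then by a similarity. This completes the proof.
\end{proof}

\end{document}
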